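\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\a{\mathfrak{a}}
\def\R{{\bf R}}
\def\id{{\rm id}}
\def\Cb{\overline{C^+}}
\def\sa{\sigma_\alpha}
\def\km{k_{\min}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\bf A formula for the Calogero--Moser action and estimates with optimal constants\\ for the Dunkl kernel for all root systems}\\[10mm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
For every finite reflection group $W$ and every multiplicity $k>0$, we compare the Dunkl kernel with $e^{\Phi_k}$, where $\Phi_k$ is essentially the action of the classical Calogero--Moser system. We find the best constants in this comparison for the quadratic mean of the kernel over $W$, for the generalized Bessel function and for the Heckman--Opdam polynomials at real arguments. For instance, the Bessel function always lies between $e^{\Phi_k}/|W|$ and $e^{\Phi_k}$. It follows that, up to a power of $N!$, every $\beta$-spherical integral is a power of Harish-Chandra's determinant and every normalized Jack polynomial is a power of a normalized Schur function. We also obtain sharp estimates of the Dunkl kernel and heat kernel in all Weyl chambers, and their uniform asymptotics as $k\to\infty$.

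\section{Introduction}

The size of the Dunkl kernel governs the Dunkl heat kernel, and with it much of the analysis attached to a reflection group. In type $A$ it also governs the spherical integrals of random matrix theory.

Let $\Sigma$ be a root system in a Euclidean space $\a$, with reflection group $W$, and let $k>0$ be a $W$-invariant function on $\Sigma$. The Dunkl operators \cite{Dunkl} are
\[
T_\xi f(X)=\partial_\xi f(X)+\sum_{\alpha\in\Sigma_+}k(\alpha)\,\alpha(\xi)\,\frac{f(X)-f(\sa X)}{\alpha(X)} .
\]
The Dunkl kernel $E_k(\cdot,Y)$ is their analytic joint eigenfunction with eigenvalues $\ip{\xi}{Y}$ and value $1$ at the origin. Its mean and its quadratic mean over $W$ are
\[
J_k(X,Y)=\frac1{|W|}\sum_{w\in W}E_k(X,wY),\qquad
E_k^{(2)}(X,Y)=\Big(\frac1{|W|}\sum_{w\in W}E_k(X,wY)^2\Big)^{1/2}.
\]
The function $J_k$ is the generalized Bessel function.

Sharp two-sided estimates of $E_k$ were found in rank one in \cite{ABDH}, for $A_2$ by Graczyk and Sawyer \cite{GS2}, and for dihedral groups by Anker and Trojan \cite{AT}. The function $J_k$ was treated for $A_n$ in \cite{GS1}. For a general root system, the bounds of Dziuba\'nski and Hejna \cite{DH} have different exponentials on the two sides, and Langen \cite{Langen} has proved upper bounds for a fixed regular $Y$.

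The constants in these results depend on $W$ and $k$ in an unspecified way, so nothing is learned when the rank or the multiplicity grows. Those regimes have been studied separately, through limit theorems. See \cite{Mat,GZ,Zuber,HM,GH} for large rank and \cite{AM,RV} for large multiplicity.

In this paper we prove an inequality which is effective in all these regimes. We define a function $\Phi_k$ by means of a Perron--Frobenius eigenvalue and identify it with a least action (Theorem \ref{action}). We then show (Theorem \ref{main}) that for all $X,Y\in\a$
\[
\frac{e^{\Phi_k(X,Y)}}{C_k}\le E_k^{(2)}(X,Y)\le e^{\Phi_k(X,Y)},\qquad
\frac{e^{\Phi_k(X,Y)}}{C_k\sqrt{|W|}}\le J_k(X,Y)\le e^{\Phi_k(X,Y)} .
\]
The constant $C_k$ is explicit, and none of the four constants can be improved. One always has $C_k\le\sqrt{|W|}$, and $C_k\le e^{d/(12k)}$ in rank $d$ if $k$ is constant. Theorem \ref{HO} gives the same bounds for the Heckman--Opdam functions with parameter in $\rho+\Cb$.

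The function $\Phi_k$ is homogeneous in the pair $(k,Y)$. Hence any constant multiplicity can be compared with $k=1$, where closed formulas exist (Corollary \ref{beta}). The inequality also yields the sharp estimate of $E_k$ in every Weyl chamber, and an asymptotic formula with relative error $O(1/k)$ uniformly in $X$ and $Y$ (Theorem \ref{chambers}).

\begin{remark}
The first order system for $(E_k(X,wY))_{w\in W}$, and the idea of differentiating its Euclidean norm, are due to de Jeu \cite{dJ}. Its behaviour at infinity was found in \cite{RdJ}. The new point is that this norm, divided by the exact contribution of the top eigenvalue, is monotone and has computable limits at both ends. The commuting matrices of Section \ref{sec:action} are the Gaudin operators of Bonnaf\'e and Rouquier \cite{BR}. In the proof of Theorem \ref{chambers} we also use chains of reflections as in \cite{DH}, barriers as in \cite{AT}, and integration in singular directions as in \cite{Langen}.
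\end{remark}

\section{Basic notation and definitions}

The root system $\Sigma$ is reduced and spans $\a$, and $d=\dim\a$. (A subspace orthogonal to $\Sigma$ would only contribute an ordinary exponential to $E_k$ and to $e^{\Phi_k}$.) We write $\alpha(X)=\ip\alpha X$ and normalize $|\alpha|^2=2$, except when a crystallographic system is specified. The open positive chamber is $C^+$, and the simple roots are $\alpha_i$. Sums and products over $\alpha$ run over $\Sigma_+$. We write $f\lesssim g$ if $f\le Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$. Put
\[
\gamma=\sum_\alpha k(\alpha),\qquad \km=\min_\alpha k(\alpha),\qquad \omega(X)=\prod_\alpha|\alpha(X)|^{2k(\alpha)},
\]
\[
c_k=(2\pi)^{-d/2}\int_\a\omega(Z)e^{-|Z|^2/2}dZ,\qquad m_k=\max_{Z\in\a}\omega(Z)e^{-|Z|^2/2},\qquad C_k=\sqrt{|W|}\,\frac{m_k}{c_k}.
\]

We have $E_k(X,Y)=E_k(Y,X)=E_k(wX,wY)$. By \cite{R99},
\begin{equation}\label{pos}
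E_k(X,Y)=\int e^{\ip ZY}d\mu_X(Z),
\end{equation}
where $\mu_X$ is a probability measure carried by the convex hull of $WX$. By \cite[Theorem 2 and Corollary 2]{RdJ},
\begin{equation}\label{RdJ}
\lim_{t\to\infty}t^\gamma e^{-t\ip XY}E_k(tX,Y)=\frac{c_k}{\sqrt{\omega(X)\omega(Y)}},\qquad X,Y\in C^+ .
\end{equation}

For a crystallographic system we put $\rho=\frac12\sum_\alpha k(\alpha)\alpha$ and $\lambda_\alpha=\ip\lambda{\alpha^\vee}$. Then $\rho_\alpha\ge k(\alpha)$ for $\alpha\in\Sigma_+$, and Macdonald's identities hold:
\begin{equation}\label{Mac}
\sum_{w\in W}\prod_\alpha\Big(1-\frac{k(\alpha)}{(w\lambda)_\alpha}\Big)=|W|,\qquad
\prod_\alpha\Big(1+\frac{k(\alpha)}{\rho_\alpha}\Big)=|W| .
\end{equation}
(Multiplied by $\prod_\alpha\lambda_\alpha$, the sum is an alternating polynomial of degree $|\Sigma_+|$. At $\lambda=\rho$ only the longest element $w_0$ contributes.)

The Macdonald--Mehta integral has the form
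\begin{equation}\label{MM}
c_k=e^{\ell(k)}\prod_j\frac{\Gamma(1+b_j)}{\Gamma(1+a_j)},
\end{equation}
where $\ell$ is linear in $k$. The following three lists of pairs $(a_j,b_j)$ cover all irreducible groups, and $c_k$ is multiplicative over irreducible factors.
\begin{itemize}
\item For constant $k$: the pairs $(k,kd_j)$, where $d_1,\dots,d_d$ are the degrees of $W$ \cite{O93,Et}.
\item For Weyl groups: the pairs $(\rho_\alpha,\rho_\alpha+k(\alpha))$, $\alpha\in\Sigma_+$ \cite{O89}.
\item For the dihedral group of order $4n$: the pairs $(k_1,2k_1)$, $(k_2,2k_2)$ and $(k_1+k_2,n(k_1+k_2))$, as one sees in polar coordinates.
\end{itemize}
In all cases $\km\le a_j<b_j$, $\sum(b_j-a_j)=\gamma$ and $\prod b_j/a_j=|W|$.

Let $\Gamma^*(z)=\Gamma(1+z)/(\sqrt{2\pi z}\,(z/e)^z)$. This function decreases on $(0,\infty)$ and satisfies $1<\Gamma^*(z)<e^{1/(12z)}$. The function $\sqrt z\,\Gamma^*(z)$ increases, because $(\log\Gamma)'(1+z)>\log z$.

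\begin{lemma}\label{Ck}
We have $C_k=\prod_j\Gamma^*(a_j)/\Gamma^*(b_j)$. Hence $1\le C_k\le\sqrt{|W|}$ and $\log C_k\le\sum_j1/(12a_j)$.
\end{lemma}

\begin{proof}
We have $c_{sk}=s^{s\gamma}(s/2\pi)^{d/2}\int(\omega(Z)e^{-|Z|^2/2})^sdZ$. Therefore $s^{-1}\log c_{sk}-\gamma\log s\to\log m_k$ as $s\to\infty$. By \eqref{MM} and Stirling's formula, $m_k=e^{\ell(k)}\prod_j(b_j/e)^{b_j}(a_j/e)^{-a_j}$. Dividing by \eqref{MM} gives the formula, and the bounds follow from the properties of $\Gamma^*$.
\end{proof}

\section{A formula for the Calogero--Moser action}\label{sec:action}

For $X,Y\in\a$ consider the symmetric operator on $\R^W$
\[
(H(X,Y)f)(w)=\ip X{wY}f(w)+\sum_\alpha k(\alpha)\big(f(\sa w)-f(w)\big).
\]
Its matrix is irreducible and nonnegative off the diagonal. By the Perron--Frobenius theorem its largest eigenvalue $\Lambda(X,Y)$ is simple and has a positive unit eigenvector $v=v(X,Y)$. Both are analytic in $(X,Y)$, and $|\Lambda(X,Y)|\le|X||Y|$. We define
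\[
\Phi_k(X,Y)=\int_0^1\Lambda(tX,Y)\,\frac{dt}t .
\]
This function is symmetric and $W$-invariant in each variable. It satisfies $|\Phi_k(X,Y)|\le|X||Y|$, $\Phi_k(tX,Y)=\Phi_k(X,tY)$ and
\begin{equation}\label{hom}
\Phi_{sk}(X,sY)=s\,\Phi_k(X,Y),\qquad s>0 .
\end{equation}
In rank one $\Phi_k=r-k-k\log\frac{r+k}{2k}$ with $r=\sqrt{k^2+(XY)^2}$. This is the exponent in Debye's expansion of the modified Bessel functions.

For $X,Y\in\Cb$ we put
\[
\delta(w)=\ip X{Y-wY}\ge0,\qquad q_w=\Lambda(X,Y)+\gamma-\ip X{wY}.
\]
The reflection part of $H$ is negative semidefinite, and $\Lambda$ is at least the diagonal entry at $\id$. Thus $\ip XY-\gamma\le\Lambda\le\ip XY$, and
\begin{equation}\label{eigv}
q_wv_w=\sum_\alpha k(\alpha)v_{\sa w},\qquad \delta(w)\le q_w\le\delta(w)+\gamma .
\end{equation}

Let $U(Z)=\sum_\alpha2k(\alpha)^2/\alpha(Z)^2$ be the Calogero--Moser potential. For $X,Y\in C^+$ define the imaginary-time action
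\[
\mathcal A_t(X,Y)=\inf\ \frac12\int_0^t\big(|\dot z(s)|^2+U(z(s))\big)\,ds ,
\]
the infimum being over $H^1$ paths in $C^+$ with $z(0)=Y$ and $z(t)=X$. This is a convex minimization problem.

\begin{theorem}\label{action}
For $X,Y\in C^+$ and $t>0$,
\begin{equation}\label{formula}
\mathcal A_t(X,Y)=\frac{|X|^2+|Y|^2}{2t}-\Phi_k(X/t,Y)-\log\frac{\sqrt{\omega(X)\omega(Y)}}{t^\gamma\,m_k}.
\end{equation}
Moreover,
\begin{equation}\label{Phiinf}
\lim_{t\to\infty}t^\gamma e^{-t\ip XY}e^{\Phi_k(tX,Y)}=\frac{m_k}{\sqrt{\omega(X)\omega(Y)}} .
\end{equation}
\end{theorem}

\begin{proof}
{\bf Step 1. Commuting operators.}
On $\R^W$ let $(\sa f)(w)=f(\sa w)$ and $(D_\xi f)(w)=\ip\xi{wY}f(w)$. Put
\[
A_\xi=D_\xi+\Theta_\xi,\qquad \Theta_\xi=\sum_\alpha k(\alpha)\frac{\alpha(\xi)}{\alpha(X)}\,\sa ,
\]
so that $A_X=H+\gamma$. Since $D_\xi\sa=\sa D_{\sa\xi}$, the commutator
\[
[D_\xi,\Theta_\eta]=-\sum_\alpha k(\alpha)\frac{\alpha(\xi)\alpha(\eta)}{\alpha(X)}\,\sa D_\alpha
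\]
is symmetric in $\xi,\eta$, and $D_\alpha\sa+\sa D_\alpha=0$.

Dunkl's lemma \cite[Proposition 1.7]{Dunkl} states that, for $w\ne\id$,
\[
\sum_{\sa\sigma_\beta=w}k(\alpha)k(\beta)\frac{b(\alpha,\beta)}{\alpha(X)\beta(X)}=0
\]
when $b(\alpha,\beta)$ is $\ip\alpha\beta$ or $\alpha(\xi)\beta(\eta)-\alpha(\eta)\beta(\xi)$. It follows that the $A_\xi$ commute, and that $\sum_iA_{e_i}^2=|Y|^2+U(X)$ for an orthonormal basis $(e_i)$. As $v$ belongs to a simple eigenvalue of $A_X$, there is a vector $P=P(X,Y)$ with
\begin{equation}\label{P}
A_\xi v=\ip\xi Pv,\qquad \ip XP=\Lambda+\gamma,\qquad |P|^2=|Y|^2+U(X).
\end{equation}
The derivative in $X$ satisfies $\partial_\eta\ip\xi P=\ip v{(\partial_\eta A_\xi)v}$, which is symmetric in $\xi,\eta$. Hence $P(\cdot,Y)$ is a gradient on $C^+$.

{\bf Step 2. A primitive of $P$.}
Replace $X$ by $tX$ and let $t\to\infty$. By \eqref{eigv}, $v_w=O(1/t)$ for $w\ne\id$. Evaluating the first equation of \eqref{P} at $w=\id$ gives
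\begin{equation}\label{Pid}
P(X,Y)=Y+\sum_\alpha k(\alpha)\frac{v_{\sa}}{v_\id}\,\frac\alpha{\alpha(X)} .
\end{equation}
So $P(tX,Y)=Y+O(t^{-2})$, locally uniformly in $X\in C^+$. We may therefore define
\[
S(X,Y)=\ip XY-\int_1^\infty\big(\Lambda(tX,Y)+\gamma-t\ip XY\big)\frac{dt}t .
\]
This function is symmetric, $S(tX,Y)=S(X,tY)$, and $S(X,Y)\le\ip XY$. Furthermore $t\partial_tS(tX,Y)=\Lambda(tX,Y)+\gamma$, and
\begin{equation}\label{Sinf}
S(tX,Y)-t\ip XY\to0\quad(t\to\infty),\ \text{locally uniformly in }X .
\end{equation}

Let $\tilde S$ be a primitive of $P(\cdot,Y)$. Then $\tilde S-S$ is constant on rays. Integrating $P$ along a segment gives $\tilde S(tX_1)-\tilde S(tX_2)=t\ip{X_1-X_2}Y+O(1/t)$. By \eqref{Sinf}, the constant is the same on all rays. Thus $\nabla_XS=P$.

By the definition of $\Phi_k$ we have $S(X,Y)-\Phi_k(X,Y)=\lim_{t\to0}(S(X,tY)-\gamma\log t)$. As $t\to0$ the vector $v(X,tY)$ tends to a constant vector, so \eqref{Pid} gives $P(X,tY)\to\frac12\nabla\log\omega(X)$ locally uniformly. Hence $S-\Phi_k-\frac12\log\omega(X)$ does not depend on $X$. By symmetry there is a constant $a$ such that
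\begin{equation}\label{SPhi}
S(X,Y)=\Phi_k(X,Y)+\tfrac12\log\big(\omega(X)\omega(Y)\big)-a .
\end{equation}

{\bf Step 3. The Hamilton--Jacobi equation.}
Fix $Y$ and put $u(t,X)=(|X|^2+|Y|^2)/(2t)-S(X,Y/t)$. Then $u\ge|X-Y|^2/(2t)$. With $P=P(X,Y/t)$,
\[
\nabla u=\frac Xt-P,\qquad \partial_tu=-\frac{|X|^2+|Y|^2}{2t^2}+\frac{\ip XP}t .
\]
By \eqref{P}, $\partial_tu+\frac12|\nabla u|^2=\frac12U$. Along any path we get
\[
\frac d{ds}u(s,z(s))=\tfrac12\big(|\dot z|^2+U(z)\big)-\tfrac12|\dot z-\nabla u|^2 .
\]
For an admissible path $|z(s)-Y|^2/s\to0$ as $s\to0$, so $u(s,z(s))\to0$ by \eqref{Sinf}. Hence $u(t,X)\le\mathcal A_t(X,Y)$.

Conversely, solve $\dot z=\nabla u(s,z)$ backwards from $z(t)=X$. The action of this solution on $[s,t]$ is $u(t,X)-u(s,z(s))\le u(t,X)$. Since $|\frac d{ds}\log\alpha(z)|\lesssim|\dot z|^2+U(z)$, the solution stays in a compact subset of $C^+$ and exists on $(0,t]$. It tends to $Y$, because $|z(s)-Y|^2/(2s)\le u(s,z(s))\le u(t,X)$. Thus $u=\mathcal A_t$.

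{\bf Step 4. The constant.}
Insert \eqref{SPhi} in the identity $\mathcal A_2(X,Y)=\inf_Z(\mathcal A_1(X,Z)+\mathcal A_1(Z,Y))$. The terms $\log\omega(X)$ and $\log\omega(Y)$ cancel. Letting $X,Y\to0$ and using $|\Phi_k(X,Z)|\le|X||Z|$, we obtain
\[
\gamma\log2+a=2a+\inf_Z\big(|Z|^2-\log\omega(Z)\big).
\]
As $\omega(\sqrt2Z)=2^\gamma\omega(Z)$, this says that $a=\log m_k$. Now \eqref{formula} is Step 3, and \eqref{Phiinf} is \eqref{Sinf}.
\end{proof}

\section{Sharp estimates of the Dunkl kernel, the Heckman--Opdam functions and the Dunkl heat kernel}

\begin{theorem}\label{main}
For every root system, every $k>0$ and all $X,Y\in\a$,
\[
\frac1{C_k}\le\frac{E_k^{(2)}(X,Y)}{e^{\Phi_k(X,Y)}}\le1,\qquad
\frac1{|W|}\le\frac1{C_k\sqrt{|W|}}\le\frac{J_k(X,Y)}{e^{\Phi_k(X,Y)}}\le1 .
\]
Both ratios equal $1$ at $X=0$. When $X,Y\in C^+$ and $X$ goes to infinity along its ray, they tend to $1/C_k$ and $1/(C_k\sqrt{|W|})$ respectively.
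\end{theorem}

For the next theorem $\Sigma$ is crystallographic. Let $F_\lambda(X;k)$ be the Heckman--Opdam hypergeometric function \cite{HS,O95}. For a dominant weight $\mu$, the function $F_{\mu+\rho}$ is the Heckman--Opdam polynomial of weight $\mu$, normalized to be $1$ at the origin. Define an operator on $\R^W$ by
\[
(B(X,\lambda)f)(w)=\ip X{w\lambda}f(w)+\sum_\alpha\frac{k(\alpha)\,\alpha(X)}{2\sinh\frac{\alpha(X)}2}\Big(e^{\pm\alpha(X)/2}f(\sa w)-\cosh\tfrac{\alpha(X)}2\,f(w)\Big),
\]
where $\pm$ is the sign of the root $w^{-1}\alpha$. Let $\Lambda^B(X,\lambda)$ be its Perron--Frobenius eigenvalue, which is analytic and vanishes at $X=0$. Put
\[
\Psi_k(X,\lambda)=\int_0^1\Lambda^B(tX,\lambda)\,\frac{dt}t .
\]

\begin{theorem}\label{HO}
For $X\in\Cb$ and $\lambda\in\rho+\Cb$,
\[
\frac1{|W|}\le\frac1{C_k\sqrt{|W|}}\le\frac{F_\lambda(X;k)}{e^{\Psi_k(X,\lambda)}}\le1 .
\]
The constants $1/(C_k\sqrt{|W|})$ and $1$ are optimal.
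\end{theorem}

Some restriction on $\lambda$ is needed. In rank one $e^{\Psi_k(X,0)}=\cosh^{-2k}(\alpha(X)/4)$, whereas $F_0(X)\asymp(1+\alpha(X))e^{-\rho(X)}$.

\begin{corollary}\label{beta}
For $s>0$, and for arguments as in Theorems \ref{main} and \ref{HO},
\[
\frac1{|W|}\le\frac{J_{sk}(X,sY)}{J_k(X,Y)^s}\le|W|^s,\qquad
\frac1{|W|}\le\frac{F_{s\lambda}(X;sk)}{F_\lambda(X;k)^s}\le|W|^s .
\]
\end{corollary}

\begin{proof}
Use \eqref{hom} and the identity $\Psi_{sk}(X,s\lambda)=s\Psi_k(X,\lambda)$.
\end{proof}

\begin{remark}
For $k\equiv1$ the denominators are given by the formulas of Harish-Chandra and Weyl. Let $W=S_N$ and $\pi(X)=\prod_{i<j}(x_i-x_j)$. For all $k=\beta/2>0$ and all $X,Y\in\R^N$ we get
\[
\frac1{N!}\le J_k(X,kY)\Big(\prod_{j<N}j!\ \frac{\det(e^{x_iy_j})}{\pi(X)\pi(Y)}\Big)^{-k}\le N!^{\,k}.
\]
For $\beta=1,2,4$ the function $J_k$ is the orthogonal, unitary or symplectic spherical integral. In the usual scaling,
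\[
\Big|\frac{\log J_k(X,kNY)}{kN^2}-\frac{\log J_1(X,NY)}{N^2}\Big|\le\max\Big(1,\frac1k\Big)\frac{\log N}N ,
\]
with no assumption on the spectra. This is a finite $N$ form of the relation between the orthogonal and unitary limits found in \cite{GZ,Zuber}.

Likewise, let $P_\mu$ be the Jack polynomial with parameter $1/k$. For real $\nu$ let $s_\nu$ be the Schur function, defined as a quotient of alternants. Then for all $z\in(0,\infty)^N$,
\[
\frac1{N!}\le\frac{P_\mu(z)}{P_\mu(1^N)}\Big(\frac{s_{\mu/k}(z)}{s_{\mu/k}(1^N)}\Big)^{-k}\le N!^{\,k}.
\]
\end{remark}

We now consider the individual Weyl chambers. A \emph{chain from $w$} is a sequence $w=w_0,w_1,\dots,w_j=\id$ in which every $w_{i+1}w_i^{-1}$ is a reflection. (In a chain, $w_0$ is just the first term.) For $X,Y\in\Cb$ and $R>0$ put
\[
M_R(w)=\max_{\text{chains from }w}\ \prod_{i=0}^{j-1}\min\Big(1,\frac R{\delta(w_i)}\Big),\qquad M_R(\id)=1 .
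\]

\begin{theorem}\label{chambers}
Let $X,Y\in\Cb$ and $w\in W$.
\begin{itemize}
\item[(i)] We have $E_k(X,wY)\,e^{-\Phi_k(X,Y)}\asymp v_w(X,Y)\asymp M_\gamma(w)$.
\item[(ii)] We have $E_k(X,wY)=\sqrt{|W|}\;v_w(X,Y)\,e^{\Phi_k(X,Y)}\big(1+O(1/\gamma)\big)$.
\item[(iii)] We have
\[
E_k(X,wY)\asymp\frac{e^{\ip XY}\,M_1(w)}{\prod_\alpha(1+\alpha(X)\alpha(Y))^{k(\alpha)}},\qquad
J_k(X,Y)\asymp\frac{e^{\ip XY}}{\prod_\alpha(1+\alpha(X)\alpha(Y))^{k(\alpha)}} .
\]
\end{itemize}
In {\rm(i)} and {\rm(ii)} the constants depend only on $W$ and on an upper bound for $\kappa=(1+\gamma)/\km$. In particular they are uniform over all constant multiplicities $k\ge1$. In {\rm(iii)} they depend on $W$ and $k$.
\end{theorem}

Unlike in Theorem \ref{main}, we do not determine how these constants depend on $W$.

\begin{remark}
Part (iii) extends the estimates of \cite{GS1,GS2,AT} to all root systems. Since $M_1(\sa)\asymp(1+\alpha(X)\alpha(Y))^{-1}$, it confirms the conjecture of \cite[Section 4]{GS2} for the chambers $C^+$ and $\sa C^+$.

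For general $w$, that conjecture has in place of $M_1(w)$ a product of factors $(1+\alpha(X)\alpha(Y))^{-1}$ over a shortest factorization of $w$ into reflections. This already fails for $A_3$. Take $w=(13)(24)$, $X=(T,0,0,-T)$ and $Y=(1,1,-1,-1)$. The only shortest factorizations use $(13)$ and $(24)$, so the conjecture, extended to the walls by continuity, gives $T^{-2}$ for large $T$. But $(23)X=X$ and $(23)wY=(14)Y$. Hence $E_k(X,wY)=E_k(X,(14)Y)$, and the true factor is $T^{-1}$.
\end{remark}

Let $p_t$ be the Dunkl heat kernel with respect to $\omega(Y)dY$. For $X,Y\in C^+$ put
\[
\mathcal G_t(X,Y)=\frac{(4\pi t)^{-d/2}\,e^{-\mathcal A_{2t}(X,Y)}}{\sqrt{\omega(X)\omega(Y)}} .
\]

\begin{corollary}\label{heat}
For $X,Y\in C^+$ and $t>0$ we have, with optimal constants,
\[
\mathcal G_t(X,Y)\le\Big(\sum_{w\in W}p_t(X,wY)^2\Big)^{1/2}\le C_k\,\mathcal G_t(X,Y).
\]
With constants as in Theorem \ref{chambers}{\rm(ii)} and {\rm(iii)} respectively,
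\begin{align*}
p_t(X,wY)&=\mathcal G_t(X,Y)\,v_w(X/(2t),Y)\big(1+O(1/\gamma)\big),\\
p_t(X,wY)&\asymp\frac{t^{-d/2}\,e^{-|X-Y|^2/(4t)}\,M_t(w)}{\prod_\alpha(t+\alpha(X)\alpha(Y))^{k(\alpha)}} .
\end{align*}
\end{corollary}

\begin{proof}
By \cite{R98},
\[
p_t(X,Y)=(4\pi t)^{-d/2}(2t)^{-\gamma}c_k^{-1}e^{-(|X|^2+|Y|^2)/(4t)}E_k(X/(2t),Y).
\]
Together with \eqref{formula} this gives
\[
\frac{p_t(X,wY)}{\mathcal G_t(X,Y)}=\frac{C_k}{\sqrt{|W|}}\,E_k(X/(2t),wY)\,e^{-\Phi_k(X/(2t),Y)} .
\]
Now apply Theorems \ref{main} and \ref{chambers} and Lemma \ref{Ck}.
\end{proof}

\section{Proof of the sharp estimates}

\subsection{Plan of the proof}

Theorems \ref{main} and \ref{HO} are proved in three steps.

{\bf Step 1.} Find a vector $f(t)$ in a Euclidean space which solves $tf'=H(t)f$ with $H(t)$ symmetric. If $\Lambda(t)$ is the largest eigenvalue of $H(t)$, then $t(\log\|f\|)'=\ip f{Hf}/\|f\|^2\le\Lambda$. Therefore
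\begin{equation}\label{mono}
\|f(t)\|\exp\Big(-\int_0^t\Lambda(r)\frac{dr}r\Big)\quad\text{is nonincreasing.}
\end{equation}

{\bf Step 2.} Compute the limit of \eqref{mono} at infinity. This limit is then a lower bound for all $t$.

{\bf Step 3.} Use positivity to pass from $\|f\|$ to the $W$-invariant function.

Theorem \ref{chambers} is then deduced from Theorem \ref{main} by maximum principles on $W$.

\subsection{Proof of Theorem \ref{main}}

Put $f_w(t)=E_k(tX,wY)$. The eigenvalue equation for $T_X$ and the identity $E_k(\sa X,wY)=E_k(X,\sa wY)$ give
\begin{equation}\label{system}
tf'=H(tX,Y)f,\qquad f_w(0)=1 .
\end{equation}
By \eqref{mono}, the ratio $E_k^{(2)}(tX,Y)e^{-\Phi_k(tX,Y)}$ is nonincreasing in $t$. It equals $1$ at $t=0$.

Let $X,Y\in C^+$ and $g_w=f_we^{-\Phi_k(tX,Y)}$. These functions are positive and bounded. By \eqref{system} and \eqref{eigv}, $g_w'\le-\ip X{Y-wY}g_w+C/t$, so $g_w\to0$ for $w\ne\id$. By \eqref{RdJ} and \eqref{Phiinf}, $g_\id\to c_k/m_k=\sqrt{|W|}/C_k$. This gives the two limits in the theorem, and the lower bound for $E_k^{(2)}$ on $C^+\times C^+$. The bound extends to $\a\times\a$ by continuity and invariance.

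Finally $E_k>0$, so $|W|^{-1/2}E_k^{(2)}\le J_k\le E_k^{(2)}$. \qed

\subsection{Proof of Theorem \ref{HO}}

By continuity we may assume that $X\in C^+$, that $\lambda\in\rho+C^+$, and that no $\lambda_\alpha$ is an integer. Then $|\mu_\alpha|>k(\alpha)$ for all $\mu\in W\lambda$. The group acts on functions by $(uf)(X)=f(u^{-1}X)$.

We use the following facts from \cite{O95,Sch,HS}. The Cherednik operators
\[
\mathcal D_\xi=\partial_\xi+\sum_\alpha\frac{k(\alpha)\alpha(\xi)}{1-e^{-\alpha}}(1-\sa)-\rho(\xi)
\]
satisfy
\begin{equation}\label{Hecke}
u\,\mathcal D_{u^{-1}\xi}\,u^{-1}=\mathcal D_\xi+\sum_{\alpha:\ u^{-1}\alpha<0}k(\alpha)\alpha(\xi)\,\sa .
\end{equation}
They have a unique analytic joint eigenfunction $G_\mu$ with eigenvalues $\ip\mu\xi$ and $G_\mu(0)=1$. It is positive for real $\mu$. For $\mu\in W\lambda$ we have $F_\lambda=|W|^{-1}\sum_uuG_\mu$. Finally, by the Harish-Chandra expansion,
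\begin{equation}\label{HC}
\lim_{t\to\infty}e^{-t\ip{\lambda-\rho}X}F_\lambda(tX)=\mathbf c(\lambda)=\prod_\alpha\frac{\Gamma(\lambda_\alpha)\,\Gamma(\rho_\alpha+k(\alpha))}{\Gamma(\lambda_\alpha+k(\alpha))\,\Gamma(\rho_\alpha)} .
\end{equation}

{\bf Step 1. A symmetric system.}
Let $V$ be the span of the $G_\mu$, $\mu\in W\lambda$. It has dimension $|W|$. For a simple root $\alpha$, \eqref{Hecke} and the uniqueness of $G_{\sa\mu}$ give
\begin{equation}\label{semi}
\sa G_\mu=-\frac{k(\alpha)}{\mu_\alpha}G_\mu+\Big(1+\frac{k(\alpha)}{\mu_\alpha}\Big)G_{\sa\mu}.
\end{equation}
So $V$ is $W$-stable, and $(uG_\lambda)_{u\in W}$ is another basis of $V$.

Put $n(\mu)=\prod_\alpha(1-k(\alpha)/\mu_\alpha)>0$. We give $V$ the scalar product for which the $G_\mu$ are orthogonal and $\|G_\mu\|^2=|W|/n(\mu)$. The $\mathcal D_\xi$ are symmetric. For $\alpha$ simple we have
\[
\frac{1+k(\alpha)/\mu_\alpha}{n(\sa\mu)}=\frac{1-k(\alpha)/\mu_\alpha}{n(\mu)} ,
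\]
so $\sa$ is symmetric by \eqref{semi}. Hence $W$ acts orthogonally, and all reflections are symmetric.

Evaluation at $X$ is represented on $V$ by the vector
\[
K_X=\frac1{|W|}\sum_\mu n(\mu)G_\mu(X)\,G_\mu .
\]
The vector $K_0$ is $W$-invariant. Averaging it over $W$ and using \eqref{Mac}, we get $K_0=F_\lambda$ and $\|K_0\|=1$.

Consider the symmetric operator on $V$
\[
\mathcal B(X)=\mathcal D_X+\rho(X)-\sum_\alpha\frac{k(\alpha)\alpha(X)}{1-e^{-\alpha(X)}}(1-\sa),
\]
whose coefficients are frozen at $X$. For $f\in V$ we have $\partial_Xf(X)=(\mathcal B(X)f)(X)$. Hence $t\partial_tK_{tX}=\mathcal B(tX)K_{tX}$. By \eqref{Hecke}, the matrix of $\mathcal B(X)$ in the basis $(uG_\lambda)$ is the transpose of $B(X,\lambda)$, so its largest eigenvalue is $\Lambda^B(X,\lambda)$. By \eqref{mono},
\[
r(t)=\|K_{tX}\|\,e^{-\Psi_k(tX,\lambda)}
\]
is nonincreasing. We have $r(0)=1$, and we write $r_\infty$ for the limit at infinity.

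{\bf Step 2. The limit.}
Let $h(t)=\sum_uh_u(t)\,uG_\lambda$ be the unit top eigenvector of $\mathcal B(tX)$ with all $h_u(t)>0$. It is analytic on $[0,\infty)$, and $h(0)=K_0$. By \eqref{Hecke}, as $t\to\infty$,
\[
t^{-1}\mathcal B(tX)\longrightarrow\mathcal B_\infty=w_0\,\mathcal D_{w_0X}\,w_0-\rho(X).
\]
The convergence is exponentially fast, and so is the decay of the derivative. The largest eigenvalue $\ip{\lambda-\rho}X$ of $\mathcal B_\infty$ is simple, with eigenvector $w_0G_{w_0\lambda}$. Therefore $h'(t)$ decays exponentially, and the limit
\[
L=\lim_{t\to\infty}\big(\Psi_k(tX,\lambda)-t\ip{\lambda-\rho}X\big)
\]
exists.

Apply \eqref{semi} along a reduced word for $w_0$. It shows that $G_{w_0\lambda}$ is obtained from $G_\lambda$ by a product of factors $a\sa+b$ with $a,b>0$. Every element of $W$ is a subword of this word, so all coordinates of $G_{w_0\lambda}$ in the basis $(uG_\lambda)$ are positive. Thus $h(\infty)=w_0G_{w_0\lambda}/\|G_{w_0\lambda}\|$, and
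\[
I=\int_0^\infty\max_u|h_u'/h_u|\,dt<\infty .
\]
The function $\varphi(t)=\ip{K_{tX}}{h(t)}=\sum_uh_u(t)G_\lambda(tu^{-1}X)$ is a sum of positive terms. So $\varphi'\ge(t^{-1}\Lambda^B(tX,\lambda)-\max_u|h_u'/h_u|)\varphi$. Since $\varphi(0)=1$ and $\varphi\le\|K_{tX}\|$, we obtain
\begin{equation}\label{crude}
e^{-I}\le r_\infty\le1 .
\end{equation}

The bounded vector $y(t)=K_{tX}e^{-\Psi_k(tX,\lambda)}$ satisfies $y'=(\mathcal B_\infty-\ip{\lambda-\rho}X)y+o(1)$. Its component orthogonal to $h(\infty)$ therefore tends to $0$, and $y\to r_\infty h(\infty)$. Taking the scalar product with $K_0$ and using \eqref{HC}, we get
\begin{equation}\label{lim}
\mathbf c(\lambda)e^{-L}=r_\infty\sqrt{n(w_0\lambda)/|W|},\qquad n(w_0\lambda)=\prod_\alpha\Big(1+\frac{k(\alpha)}{\lambda_\alpha}\Big).
\end{equation}
On the other hand, the definition of $\Gamma^*$, \eqref{Mac} and Lemma \ref{Ck} give
\[
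\mathbf c(\lambda)=e^{L'}\,Q\,\sqrt{n(w_0\lambda)/|W|},\qquad Q=\frac1{C_k}\prod_\alpha\frac{\Gamma^*(\lambda_\alpha)}{\Gamma^*(\lambda_\alpha+k(\alpha))}\ge\frac1{C_k}.
\]
Here $L'=\sum_\alpha(\chi_\alpha(\lambda_\alpha)-\chi_\alpha(\rho_\alpha))$, with $\chi_\alpha(z)=z\log z-(z+k(\alpha))\log(z+k(\alpha))$. So $r_\infty=e^{L'-L}Q$.

Now replace $(k,\lambda)$ by $(sk,s\lambda)$, and let $s\to\infty$ through values for which no $s\lambda_\alpha$ is an integer. The matrix $B$, and the numbers $L$ and $L'$, are multiplied by $s$. The Gram matrix of $(uG_\lambda)$ depends only on the ratios $k(\alpha)/\mu_\alpha$, so the $h_u$ and $I$ do not change. Also $Q\to1$. By \eqref{crude}, $e^{s(L'-L)}$ stays bounded away from $0$ and $\infty$, which forces $L=L'$. For the original parameters this gives $r_\infty=Q$. Hence $1/C_k\le r(1)\le1$.

{\bf Step 3. The invariant function.}
We have $F_\lambda(X)=\ip{K_X}{K_0}\le\|K_X\|$. By positivity $G_\mu(X)\le|W|F_\lambda(X)$, so
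\[
\|K_X\|^2=\frac1{|W|}\sum_\mu n(\mu)G_\mu(X)^2\le F_\lambda(X)\sum_\mu n(\mu)G_\mu(X)=|W|\,F_\lambda(X)^2 .
\]
This proves the inequalities. The upper bound is attained at $X=0$. By \eqref{lim}, $F_\lambda e^{-\Psi_k}$ tends along the ray to $Q\sqrt{n(w_0\lambda)/|W|}$, and this tends to $1/(C_k\sqrt{|W|})$ when all $\lambda_\alpha\to\infty$. \qed

\subsection{Proof of Theorem \ref{chambers}(i)}

Fix $X,Y\in\Cb$. In this subsection and the next, $\delta$, $q$, $v$ and $M_R$ are evaluated at $(e^sX,Y)$ with $s\in\R$, and a prime means $d/ds$. Constants depend only on $W$ and on the bound for $\kappa$. Put $n=|W|$ and $\tau=1/(1+\gamma)$, so that $\km\tau=1/\kappa$ and $\gamma\ge\km\ge\max(1,\gamma)/\kappa$.

Let $g_w(s)=E_k(e^sX,wY)e^{-\Phi_k(e^sX,Y)}$. By \eqref{system} and Theorem \ref{main},
\begin{equation}\label{g}
g_w'=-q_wg_w+\sum_\alpha k(\alpha)g_{\sa w},\qquad n^{-1/2}\le\max_wg_w\le n^{1/2}.
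\end{equation}

We need three properties of $M_R$.
\begin{itemize}
\item[(a)] For $w\ne\id$, $M_R(w)=\min(1,R/\delta(w))\max_\alpha M_R(\sa w)$.
\item[(b)] $M_R\le M_{R'}\le(R'/R)^nM_R$ for $R\le R'$. Equivalently, $M_R(w)$ is nonincreasing in $s$ and $e^{ns}M_R(w)$ is nondecreasing.
\item[(c)] From every $w$ there is a chain of fewer than $n$ steps along which $\delta$ does not increase. In particular $M_R(w)=1$ if $\delta(w)\le R$.
\end{itemize}
Property (a) is immediate, and (b) holds because it suffices to consider chains without repetition. For (c), follow a reduced word: if $w^{-1}\alpha_i<0$, then $\delta(w)-\delta(\sigma_{\alpha_i}w)=-e^s\alpha_i(X)\alpha_i(wY)\ge0$.

{\bf Step 1. The vector $v$.}
Let $w$ maximize $v_w/M_{2\gamma}(w)$. If $\delta(w)>2\gamma$, then \eqref{eigv} and (a) would give $\delta(w)v_w\le\frac12\delta(w)v_w$, which is impossible. So $M_{2\gamma}(w)=1$, and the maximum is at most $1$. Hence $v\le M_{2\gamma}\lesssim M_\gamma$.

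By \eqref{eigv}, for all $w$ and $\alpha$,
\begin{equation}\label{stepv}
v_w\ge\frac{\km}{\gamma+\delta(w)}\,v_{\sa w}\ge\frac1{2\kappa}\min\Big(1,\frac\gamma{\delta(w)}\Big)v_{\sa w}.
\end{equation}
At a maximum point $w$ of $v$ we have $v_w\ge n^{-1/2}$, and $\delta(w)\le\gamma$ by \eqref{eigv}. Using \eqref{stepv} along the chain in (c), we get $v_\id\gtrsim1$. Using it along an optimal chain, we then get $v\gtrsim M_\gamma$.

{\bf Step 2. Upper bound for $g$.}
Let $R=2(\gamma+n)$. We claim that $g_w<2\sqrt n\,M_R(w)$ for all $w$ and $s$. This holds for $s$ near $-\infty$, where $M_R=1$. Suppose that equality occurs for the first time at $(s,w)$. Then $M_R(w)<1$, so $\delta(w)>R$. By \eqref{g} and (a),
\[
g_w'(s)\le\Big(-\delta(w)+\frac{\gamma\,\delta(w)}R\Big)g_w(s)<-n\,g_w(s).
\]
But (b) gives $g_w(r)<e^{n(s-r)}g_w(s)$ for $r<s$, so that $g_w'(s)\ge-ng_w(s)$. This contradiction proves the claim. Since $R\lesssim\gamma$, we conclude that $g\lesssim M_\gamma$.

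{\bf Step 3. Lower bound for $g$.}
Given $s$, choose $w^*$ with $g_{w^*}(s-\tau)\ge n^{-1/2}$. By Step 2, $\delta(w^*)\lesssim\gamma$ at time $s-\tau$, hence on all of $[s-\tau,s]$. On this interval $q_w\le C\gamma$ for every $w$ in the chain from $w^*$ given by (c). If this chain has $j$ steps, then integrating \eqref{g} successively along it gives
\[
g_\id(s)\ge e^{-C\gamma\tau}\,\frac{(\km\tau)^j}{j!}\,g_{w^*}(s-\tau)\gtrsim1 .
\]

Put $\hat g_w(s)=\inf_{r\le s}g_w(r)$, so that $\hat g_\id\gtrsim1$. Fix $s$ and let $\delta(w)$ be taken at time $s$. On $(-\infty,s]$ we have $g_w'\ge-(\gamma+\delta(w))g_w+\km\,\hat g_{\sa w}(s)$. Integrating from $-\infty$ shows that $\hat g$ satisfies \eqref{stepv}. As in Step 1, $g\ge\hat g\gtrsim M_\gamma$. \qed

\subsection{Proof of Theorem \ref{chambers}(ii)}

Put $u_w=g_w/(\sqrt n\,v_w)$ and $b_w=v_w'/v_w$. By (i), $u\asymp1$. Define the Markov generator
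\[
(\mathcal Lf)_w=\sum_\alpha k(\alpha)\frac{v_{\sa w}}{v_w}\,(f_{\sa w}-f_w).
\]
Its total jump rate at $w$ is $q_w\le\gamma+\delta(w)$. From \eqref{g}, \eqref{eigv} and the derivative of \eqref{eigv} we get
\begin{equation}\label{ub}
u'=\mathcal Lu-bu,\qquad \mathcal Lb=q' .
\end{equation}

For fixed $s$ and $w\ne\id$, let $w^\flat$ be the second term of a shortest chain realizing $M_\gamma(w)$. Iterating $w\mapsto w^\flat$ leads to $\id$ in fewer than $n$ steps. We have $M_\gamma(w^\flat)/M_\gamma(w)=\max(1,\delta(w)/\gamma)$. So by (i),
\begin{equation}\label{rate}
\text{the rate of the jump from $w$ to $w^\flat$ is at least }c\,(\gamma+\delta(w)).
\end{equation}

{\bf Step 1. The vector $b$ is bounded.}
First order perturbation theory gives $q_w'=\delta(w)-\sum_{w'}v_{w'}^2\delta(w')$. By \eqref{eigv}, $\sum v_w^2\delta(w)\le\sum q_wv_w^2\le\gamma$. Hence $|q_w'|\le\gamma+\delta(w)$.

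Let $\theta=\max b-b\ge0$. Then $\mathcal L\theta=-q'$, and \eqref{rate} gives $\theta_{w^\flat}\lesssim\theta_w+1$. Starting from a zero of $\theta$, we get $\max b\le b_\id+C$. In the same way $\min b\ge b_\id-C$. Since $\sum v_w^2b_w=0$, it follows that $|b|\lesssim1$.

{\bf Step 2. The vector $u$ is almost constant.}
Let $\Pi$ be the propagator of $f'=\mathcal Lf$ from time $s-\tau$ to time $s$. It is the transition matrix of the Markov chain with generator $\mathcal L$, run backwards from time $s$. Take $w^\flat$ and $\delta$ at time $s$. By (i) and (b), \eqref{rate} remains true on $[s-\tau,s]$ with a smaller $c$.

From a state $w\ne\id$, the next jump therefore goes to $w^\flat$ and occurs within time $\tau/n$ with probability at least $c(1-e^{-\gamma\tau/n})\gtrsim1$. Once at $\id$, the chain stays there with probability at least $e^{-\gamma\tau}\ge e^{-1}$. Thus $\Pi(w,\id)\ge c'>0$ for all $w$.

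Write ${\rm osc}\,u=\max u-\min u$. By \eqref{ub}, Step 1 and Duhamel's formula,
\[
{\rm osc}\,u(s)\le(1-c')\,{\rm osc}\,u(s-\tau)+C\tau .
\]
As $u$ is bounded, this gives ${\rm osc}\,u\lesssim\tau\le1/\gamma$.

Finally $\sum v_w^2=1$, and $C_k^{-2}\le\sum v_w^2u_w^2\le1$ by Theorem \ref{main}. Lemma \ref{Ck} gives $\log C_k\lesssim1/\gamma$. Hence $u_w=1+O(1/\gamma)$. \qed

\subsection{Proof of Theorem \ref{chambers}(iii)}

Constants may now depend on $k$. By (i), (b) and Theorem \ref{main}, it suffices to estimate $E_k(X,Y)$, and by continuity we may take $X,Y\in C^+$.

Let $(\varpi_i)$ be the basis dual to the simple roots. We join $0$ to $X$ by the path
\[
Z(t)=\sum_i\min(\alpha_i(X),t)\,\varpi_i,\qquad 0\le t\le\max_i\alpha_i(X).
\]
We have $|Z|\lesssim t$ and $0\le\alpha(\dot Z)\lesssim1$. If $\alpha(\dot Z)\ne0$, then $\alpha$ involves a simple root with $\alpha_i(Z)=t$, and so $\alpha(Z)\asymp t$.

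Put $r_\alpha=E_k(Z,\sa Y)/E_k(Z,Y)$. The eigenvalue equation for $T_{\dot Z}$ gives
\begin{multline*}
\frac d{dt}\Big(\log E_k(Z,Y)-\ip ZY+\sum_\alpha k(\alpha)\log\big(1+\alpha(Z)\alpha(Y)\big)\Big)\\
=\sum_\alpha k(\alpha)\frac{\alpha(\dot Z)}{\alpha(Z)}\Big(r_\alpha-\frac1{1+\alpha(Z)\alpha(Y)}\Big).
\end{multline*}
By \eqref{pos}, $|\log r_\alpha|\le|Z|\,|Y-\sa Y|\lesssim t\alpha(Y)$. By (i), $r_\alpha\lesssim1/(\alpha(Z)\alpha(Y))$. So the term of index $\alpha$ is bounded by
\[
\frac Ct\min\Big(t\alpha(Y),\frac1{t\alpha(Y)}\Big),
\]
whose integral over $(0,\infty)$ is $2C$. The function being differentiated vanishes at $t=0$. It is therefore bounded at $Z=X$, uniformly in $X$ and $Y$. \qed

\end{document}
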